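\documentclass[12pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\T}{\mathbf T}
\newcommand{\E}{\mathbf E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title{Cumulant bounds for gradient Gibbs measures and application to the smoothness of the surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}
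\maketitle

\begin{abstract}
The macroscopic behaviour of the $\nabla\phi$ interface model with a uniformly convex potential is governed by its surface tension. Away from perturbative regimes, this function was known to be $C^2$, and $C^{2,\beta}$ if the Hessian of the potential is H\"older continuous. We prove that it is $C^\infty$ in every dimension $d\ge2$, for every uniformly convex potential with Lipschitz gradient. We also show that all cumulants of macroscopic averages of the field are as small as for independent variables, up to an arbitrarily small power. The proof treats the vertices of the Polchinski flow as hyperedges, and reduces bounds of all orders to an estimate on the vertex with two legs.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

In \cite{FS} Funaki and Spohn derived the large scale motion of a random interface from its microscopic energy. Let $d\ge2$, let $\T=(\Z/N\Z)^d$ with $N\ge2$, and write $\nabla_i\phi(x)=\phi(x+e_i)-\phi(x)$. The interface with tilt $p\in\R^d$ is the probability measure
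\begin{equation}\label{e:model}
\mu_{N,p}(d\phi)=\exp\Big(N^d\sigma_N(p)-\sum_{x\in\T}V(p+\nabla\phi(x))\Big)\,d\phi
\end{equation}
on functions $\phi:\T\to\R$ of mean zero. The normalisation defines $\sigma_N(p)$. Our only assumption on $V:\R^d\to\R$ is that, for some $0<\lambda\le\Lambda<\infty$,
\begin{equation}\label{e:convex}
V-\tfrac\lambda2|\cdot|^2\quad\text{and}\quad\tfrac\Lambda2|\cdot|^2-V\quad\text{are convex.}
\end{equation}
The \emph{surface tension} is
\[
\sigma(p)=\lim_{N\to\infty}\big(\sigma_N(p)-\sigma_N(0)\big).
\]
The limit is constructed in \cite{FS} for the usual potentials, which are sums over edges. For general $V$ the reader may take $\sigma$ to be any locally uniform subsequential limit.

The surface tension determines the hydrodynamic equation $\partial_tu=\nabla\cdot D\sigma(\nabla u)$ \cite{FS} and the large deviation functional $\int\sigma(\nabla u)$ \cite{DGI}. It is a free energy, so a singularity in one of its derivatives would be a phase transition. It was shown in \cite{FS,DGI} that $\sigma$ is uniformly convex and $C^{1,1}$. The existence of a continuous Hessian remained open for about twenty years. The best results that we know are the following.

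\begin{theorem}[Armstrong--Wu \cite{AW}, Armstrong--Dario \cite{AD}]
Let $V(\eta)=\sum_iv(\eta_i)$ satisfy \eqref{e:convex}, with $v$ even. Then $\sigma\in C^2(\R^d)$. If $v''$ is H\"older continuous, then $\sigma\in C^{2,\beta}(\R^d)$ for some $\beta>0$.
\end{theorem}

Higher derivatives of $\sigma_N$ are sums of truncated correlations of the gradient field. These sums cannot be bounded term by term, since the two-point function already decays only like $|x|^{-d}$. For small perturbations of a quadratic potential they can be controlled by the renormalisation group \cite{GK,BY,ABKM}. Conlon and Spencer \cite{CoS} bound a third cumulant in two dimensions, under a restriction on $\Lambda/\lambda$. In the related problem of nonlinear homogenisation, Armstrong, Ferguson and Kuusi \cite{AFK} show that a smooth Lagrangian has a smooth homogenised Lagrangian.

For \eqref{e:model} at arbitrary contrast we know of no proof that $\sigma$ has a third derivative, even when $V$ is smooth. Our main result gives derivatives of all orders, and it requires no further regularity of $V$.

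\begin{theorem}\label{t:main}
Let $d\ge2$ and let $V$ satisfy \eqref{e:convex}. Then $\sigma\in C^\infty(\R^d)$. For every $n\ge2$ there is a constant $C$, depending only on $n,d,\lambda,\Lambda$, such that
\[
\sup_{p\in\R^d}|D^n\sigma(p)|\le C.
\]
\end{theorem}

The same estimates quantify the central limit theorem of Naddaf and Spencer \cite{NS}; see also \cite{GOS}. For $h\in C^\infty(\R^d/\Z^d)$ put
\[
\Phi_N(h)=N^{-1-d/2}\sum_{x\in\T}h(x/N)\phi(x).
\]
We write $\kappa$ for joint cumulants (see Appendix~\ref{s:app}).

\begin{theorem}\label{t:clt}
Let $V$ satisfy \eqref{e:convex}. For $n\ge3$, $\eps>0$ and smooth $h_1,\dots,h_n$ one has, under $\mu_{N,p}$,
\[
\big|\kappa\big(\Phi_N(h_1),\dots,\Phi_N(h_n)\big)\big|\le C N^{-d(n-2)/2+\eps}.
\]
The constant depends only on $n,\eps,d,\lambda,\Lambda$ and the $h_i$.
\end{theorem}

Apart from $\eps$, this is the order of the $n$th cumulant of a normalised sum of $N^d$ independent variables.

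\begin{remark}
Theorem~\ref{t:main} and the De Giorgi--Nash and Schauder estimates imply that minimisers of $\int\sigma(\nabla u)$ are $C^\infty$ in the interior of their domain. The same holds at positive times for solutions of the hydrodynamic equation.
\end{remark}

\begin{remark}
We do not prove that $\sigma$ is analytic, and we use the upper bound in \eqref{e:convex} throughout.
\end{remark}

\subsection{Cumulant estimates for effective vertices}

We borrow the language of hyperedges from a method of Chandra and Shen \cite{CS}, developed for singular SPDEs with non-Gaussian noise. They keep each joint cumulant as a single hyperedge, described by a fixed cost per leg and by decay in its diameter. Power counting then reduces moment bounds of every order to conditions on a few elementary graphs. There the hyperedge bounds are a hypothesis on the noise. Here the field has long range correlations, and we have to produce the hyperedges first.

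To do so we integrate out the fluctuations below a length $\ell$, which gives an effective potential $\cV_\ell$. Its derivatives, the \emph{vertices}, are cumulants of a measure with correlation length $\ell$. By convexity alone they are hyperedges that cost $\ell^{d/2}$ per leg. We need to replace the resulting bound $\ell^{dn/2}$ on a vertex with $n$ legs by $\ell^{d+\eps}$.

As $\ell$ grows, new vertices arise by joining two hyperedges with a propagator. This operation is neutral for the power counting that we want. It involves only vertices of lower order, unless one of the two has exactly two legs. Hence everything follows by induction once the two-leg vertex is smaller than $\ell^d$ by a power of $\ell$. We obtain that gain from a superlinear recursion. No smoothness of $V$ is needed because a derivative in a gradient direction can be moved onto the Gaussian part of the measure.

The flow is that of Polchinski \cite{Pol}, in the probabilistic form described in \cite{BBD}. Flow equations for cumulants were used for singular SPDEs by Duch \cite{Duch}. The use of a monotone quantity to start a quantitative homogenisation argument goes back to Armstrong and Smart \cite{AS}. We use no theorem from these papers or from \cite{CS}. Our inputs are the Pr\'ekopa--Leindler and Brascamp--Lieb inequalities \cite{BL} and the Helffer--Sj\"ostrand formula \cite{HS}.

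Section~\ref{s:flow} sets up the flow. Section~\ref{s:bounds} proves the bounds on the vertices, ending with Theorem~\ref{t:vertices}. Section~\ref{s:appl} deduces Theorems~\ref{t:clt} and~\ref{t:main}.

\section{The Polchinski flow}\label{s:flow}

In this section and the next, $V$ is smooth and its derivatives of order at least two are bounded. Constants in $\lesssim$, and the constants $c,C$, depend only on $d,\lambda,\Lambda$ and on indices such as $n,q,M,\eps$. They never depend on higher derivatives of $V$, on $p$, or on any length scale.

A \emph{field} is a map $\T\to\R^d$, and a \emph{gradient} is a field of the form $\nabla v$. Vectors of $\R^d$ are identified with constant fields. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and norm of $\ell^2(\T)$, and $|x|$ for the distance to the origin in $\T$. A dot denotes $\ell\partial_\ell$.

For each $\ell\in[1,N]$ we fix a partition of unity $(\chi^\ell_z)$. The function $\chi^\ell_z\ge0$ is supported in the ball of radius $\ell$ about $z$ and satisfies $|\nabla\chi_z^\ell|\lesssim\ell^{-1}$. Any ball of radius $\ell$ contains $O(1)$ of the centres $z$.

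\subsection{The infrared cutoff}

Let $Q_\ell=\exp(-\ell^2\nabla^*\nabla)$. For $1\le\ell\le N$ its kernel satisfies
\[
|Q_\ell(x)|+\ell|\nabla Q_\ell(x)|\lesssim\ell^{-d}e^{-|x|/\ell}.
\]
Let $\Pi$ be the projection onto constants. Fix a smooth nonincreasing function $\vartheta$ with $\vartheta=1$ on $[0,\frac12]$ and $\vartheta(1)=0$, and set
\[
R_\ell=\ell^{-2}\big(\vartheta(\ell/N)Q_\ell^2+(1-\vartheta(\ell/N))\Pi\big),\qquad H_\ell=\nabla^*\nabla+\ell^{-2}.
\]
Then $R_\ell$ decreases with $\ell$, and $R_N$ vanishes on functions of mean zero. Moreover
\begin{equation}\label{e:R}
H_\ell\lesssim\nabla^*\nabla+R_\ell\le H_\ell,\qquad |R_\ell(x)|\lesssim\ell^{-d-2}e^{-|x|/\ell}.
\end{equation}
For $\ell\le N/2$ the lower bound follows from $t+e^{-2t}\gtrsim1+t$. For $\ell\ge N/2$ it is the Poincar\'e inequality on $\T$.

The regularised surface tension is
\[
\sigma_{\ell,N}(p)=-N^{-d}\log\int_{\Pi\phi=0}\exp\Big(-\sum_xV(p+\nabla\phi(x))-\tfrac12(\phi,R_\ell\phi)\Big)\,d\phi .
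\]

\begin{lemma}\label{l:sigma}
One has $\lambda\le D^2\sigma_{\ell,N}\le\Lambda$ and $|\sigma_{\ell,N}-\sigma_N|\lesssim\ell^{-d}$.
\end{lemma}

\begin{proof}
The Hessian is the mean of $V''$ minus a covariance matrix, so it is at most $\Lambda$. Since $\sum_x|p+\nabla\phi|^2=N^d|p|^2+\|\nabla\phi\|^2$, the function $\sum_xV(p+\nabla\phi)-\frac\lambda2N^d|p|^2$ is jointly convex in $(p,\phi)$. The lower bound then follows from the Pr\'ekopa--Leindler inequality.

Next, $\dot\sigma_{\ell,N}$ is the expectation of $\frac12N^{-d}(\phi,\dot R_\ell\phi)$. The variable $\phi$ is centred by translation invariance. The Brascamp--Lieb inequality and \eqref{e:R} therefore give
\[
|\dot\sigma_{\ell,N}|\lesssim N^{-d}\sum_\xi e^{-c\ell^2|\xi|^2}\lesssim\ell^{-d},
\]
where $\xi$ runs over the dual torus. Integrate from $\ell$ to $N$ and use $\sigma_{N,N}=\sigma_N$.
\end{proof}

\subsection{Effective potentials}

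Fix a tilt $p$ and a final scale $L\in[1,N]$. All scales below lie in $[1,L]$. Define
\[
\bar a=D^2\sigma_{L,N}(p),\qquad U(\eta)=V(p+\eta)-\tfrac12\eta\cdot\bar a\eta,
\]
and
\[
G_\ell=(\nabla^*\bar a\nabla+R_\ell)^{-1},\qquad C_\ell=\nabla G_\ell\nabla^*.
\]
The operators $C_\ell$ annihilate constants and take values in the gradients.

\begin{lemma}\label{l:C}
For $\ell\le\ell'$ one has $0\le C_{\ell'}-C_\ell\lesssim Q_\ell^2$. For $k\le2$ and every $M$,
\begin{equation}\label{e:Cdot}
|\nabla^k\dot C_\ell(x)|\lesssim\ell^{-d-k}(1+|x|/\ell)^{-M}.
\end{equation}
\end{lemma}

\begin{proof}
We have $C_{\ell'}-C_\ell=\nabla G_{\ell'}(R_\ell-R_{\ell'})G_\ell\nabla^*$. At a frequency $\xi\ne0$, the three middle symbols are nonnegative and are bounded by $C|\xi|^{-2}$, $\ell^{-2}\hat Q_\ell^2$ and $C\ell^2$ respectively. This gives the first claim.

If $\ell\le N/2$, the symbol of $\dot C_\ell=-\nabla G_\ell\dot R_\ell G_\ell\nabla^*$ extends to a smooth periodic function of $\xi$. Its derivatives of order $j$ are $O(\ell^je^{-c\ell^2|\xi|^2})$ on $[-\pi,\pi]^d$. Integration by parts gives \eqref{e:Cdot} on $\Z^d$, and periodisation gives it on $\T$. If $\ell\ge N/2$, it suffices to sum the Fourier series in absolute value.
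\end{proof}

Write $\E_G$ for expectation over a centred Gaussian function $\zeta$ with covariance $G$. For a field $F$ define
\begin{equation}\label{e:V}
\cV_\ell(F)=-\log\E_{G_\ell}\exp\Big(-\sum_xU\big(F(x)+\nabla\zeta(x)\big)\Big).
\end{equation}
Let $\langle\cdot\rangle_{\ell,F}$ denote expectation under the corresponding probability measure on $\zeta$. The negative logarithm of its density has Hessian
\begin{equation}\label{e:hess}
\nabla^*V''(p+F+\nabla\zeta)\nabla+R_\ell .
\end{equation}
We regard $J_\ell=D\cV_\ell$ as a field and $W_\ell=D^2\cV_\ell$ as a symmetric operator on fields, and we write $W_\ell[f,g]=(f,W_\ell g)$.

For a constant field $u$ we have $\sum_xu\cdot\bar a\nabla\zeta=0$, so
\begin{equation}\label{e:const}
\cV_L(u)=N^d\big(\sigma_{L,N}(p+u)-\tfrac12u\cdot\bar au\big)+\text{const}.
\end{equation}
Our choice of $\bar a$ thus ensures that $D^2\cV_L(0)[u,u]=0$.

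Gradient directions play a special role. Let $X_v=(G_\ell^{-1}v,\zeta)$. The substitution $\zeta\to\zeta-v$ gives, for any function $A$ of $F+\nabla\zeta$,
\begin{equation}\label{e:shift}
\begin{gathered}
\langle A\rangle_{\ell,F+\nabla v}=\frac{\langle Ae^{X_v}\rangle_{\ell,F}}{\langle e^{X_v}\rangle_{\ell,F}},\\
\cV_\ell(F+\nabla v)=\cV_\ell(F)+\tfrac12(v,G_\ell^{-1}v)-\log\langle e^{X_v}\rangle_{\ell,F}.
\end{gathered}
\end{equation}

\subsection{The fluctuation process}

For $\ell\le\ell'$ define
\[
P_{\ell,\ell'}\Psi(F)=e^{\cV_{\ell'}(F)}\,\E_{G_{\ell'}-G_\ell}\big[e^{-\cV_\ell(F+\nabla\zeta)}\Psi(F+\nabla\zeta)\big].
\]
Covariances add under Gaussian convolution, so these are consistent Markov kernels. Let $(F_\ell)$ be the associated Markov process, which starts from $F_L=0$ and runs towards smaller $\ell$. Its law is invariant under translations of $\T$. We use $\E$ and $\|\cdot\|_{L^q}$ for this process. When no argument is shown, $\cV_\ell$ and its derivatives are evaluated at $F_\ell$.

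\begin{lemma}\label{l:poincare}
For $2\le q<\infty$ and under each measure $P_{\ell,\ell'}(F,\cdot)$,
\[
\|\Psi-P_{\ell,\ell'}\Psi(F)\|_{L^q}\lesssim\big\|\big(D\Psi,(C_{\ell'}-C_\ell)D\Psi\big)^{1/2}\big\|_{L^q}.
\]
In particular, if $|\Psi(F+w)-\Psi(F)|\le b\|w\|$ for all $F$ and all gradients $w$, then
\begin{equation}\label{e:conc}
\|\Psi(F_\ell)-\E\Psi(F_\ell)\|_{L^q}\lesssim b.
\end{equation}
\end{lemma}

\begin{proof}
Put $A(y,y')=G_\ell^{1/2}y+(G_{\ell'}-G_\ell)^{1/2}y'$. The measure in question is the law of $F+\nabla(G_{\ell'}-G_\ell)^{1/2}y'$ when $(y,y')$ has density proportional to
\[
\exp\Big(-\tfrac12\|y\|^2-\tfrac12\|y'\|^2-\sum_xU\big(F+\nabla A(y,y')\big)\Big).
\]
We have $U''\ge-(1-\lambda/\Lambda)\bar a$. Since $AA^*=G_{\ell'}$, we also have $A^*\nabla^*\bar a\nabla A\le1$. The negative logarithm of the density therefore has Hessian at least $\lambda/\Lambda$. The claim is the Poincar\'e inequality for this measure. Its $L^q$ form follows from the $L^2$ form by the usual application to powers of the function. For \eqref{e:conc} take $\ell'=L$.
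\end{proof}

We need two identities. Differentiating $e^{-\cV_{\ell'}(F)}=\E_{G_{\ell'}-G_\ell}e^{-\cV_\ell(F+\nabla\zeta)}$ twice gives
\begin{equation}\label{e:twoscale}
W_{\ell'}[f,g]=\E\big[W_\ell[f,g]\,\big|\,F_{\ell'}\big]-\Cov\big((J_\ell,f),(J_\ell,g)\,\big|\,F_{\ell'}\big).
\end{equation}
In the second identity, $g_I$ stands for the list $(g_i)_{i\in I}$.

\begin{lemma}\label{l:duhamel}
For $n\ge1$, $\ell\le\ell'$ and fields $g_1,\dots,g_n$, one has as functions of $F$
\begin{multline}\label{e:duhamel}
D^nJ_{\ell'}[g_1,\dots,g_n]=P_{\ell,\ell'}D^nJ_\ell[g_1,\dots,g_n]\\
-\int_\ell^{\ell'}\sum_{\emptyset\ne I\subset\{1,\dots,n\}}P_{s,\ell'}\Big(D^{n-|I|+1}J_s\big[g_{I^c},\dot C_sD^{|I|}J_s[g_I]\big]\Big)\frac{ds}s .
\end{multline}
\end{lemma}

\begin{proof}
Let $\Delta_s\Psi=\operatorname{tr}(\dot C_sD^2\Psi)$ and $\mathcal G_s\Psi=\frac12\Delta_s\Psi-D\Psi[\dot C_sJ_s]$. The function $e^{-\cV_s}$ solves the heat equation with generator $\frac12\Delta_s$. It follows that
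\[
\dot J_s=\mathcal G_sJ_s,\qquad s\partial_s\big(P_{s,\ell'}\Psi_s\big)=P_{s,\ell'}(\dot\Psi_s-\mathcal G_s\Psi_s).
\]
Differentiate the first equation in the directions $g_1,\dots,g_n$. With $\Psi_s=D^nJ_s[g_1,\dots,g_n]$, the Leibniz rule shows that $\dot\Psi_s-\mathcal G_s\Psi_s$ is minus the sum over $I$ of the terms in parentheses in \eqref{e:duhamel}. Now integrate the second equation.

All these operations are justified because the space is finite dimensional, the measures are uniformly log-concave, and the derivatives of $\cV_s$ of order at least two are bounded for fixed $N$ and $V$ (see Remark~\ref{r:smooth}).
\end{proof}

\section{Bounds on the vertices}\label{s:bounds}

\subsection{Vertices as hyperedges}

We first prove a bound that holds for every background $F$. For a small $c>0$ define the local averages
\[
[g]_z=\Big(\ell^{-d}\sum_ye^{-c|y-z|/\ell}|g(y)|^2\Big)^{1/2}.
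\]

\begin{proposition}\label{p:hyper}
Let $n\ge2$, and let $c$ be small enough depending on $n,d,\lambda,\Lambda$. For all fields $F,g_1,g_2$ and all gradients $g_3,\dots,g_n$,
\begin{equation}\label{e:hyper}
|D^n\cV_\ell(F)[g_1,\dots,g_n]|\lesssim\ell^{d(n-2)/2}\sum_{z\in\T}\prod_{i=1}^n[g_i]_z .
\end{equation}
\end{proposition}

\begin{proof}
Partition $\T$ into boxes with sides comparable to $\ell$, and write $\|\cdot\|_B$ for the $\ell^2$ norm on a box $B$. It suffices to show that if $g_1$ is supported in a box $B$ and $z\in B$, then the left side of \eqref{e:hyper} is at most a constant times
\begin{equation}\label{e:onebox}
\|g_1\|_B\prod_{i\ge2}\ell^{d/2}[g_i]_z .
\end{equation}
Indeed $\|g_1\|_B\lesssim\ell^{d/2}[g_1]_z$, so we can then average over $z\in B$ and sum over $B$.

Put $\eta=F+\nabla\zeta$ and
\[
U'[g]=\sum_xg\cdot U'(\eta),\qquad U''[g,g']=\sum_xg\cdot U''(\eta)g'.
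\]
By \eqref{e:V},
\[
D^2\cV_\ell[g_1,g_2]=\langle U''[g_1,g_2]\rangle_{\ell,F}-\kappa(U'[g_1],U'[g_2]).
\]
For $i\ge3$ write $g_i=\nabla v_i$, where $v_i$ has mean zero on $B$. By \eqref{e:shift}, differentiation in the direction $g_i$ appends $X_{v_i}$ to a cumulant. Hence $D^n\cV_\ell[g_1,\dots,g_n]$ equals
\begin{equation}\label{e:ascum}
\kappa\big(U''[g_1,g_2],X_{v_3},\dots,X_{v_n}\big)-\kappa\big(U'[g_1],U'[g_2],X_{v_3},\dots,X_{v_n}\big).
\end{equation}
Only two derivatives of $V$ appear here.

We split $U'[g_2]=\sum_{B'}U'[g_2\mathbf 1_{B'}]$ and $X_v=\sum_{B'}X_{v,B'}$, where
\[
X_{v,B'}=\sum_{x\in B'}\big(\bar a\nabla v\cdot\nabla\zeta+(R_\ell v)\zeta\big)(x).
\]
In terms of the seminorm $|\cdot|_\ell$ of Lemma~\ref{l:cluster},
\[
|U'[g\mathbf 1_{B'}]|_\ell\lesssim\|g\|_{B'},\qquad |X_{v,B'}|_\ell\lesssim\|\nabla v\|_{B'}+\ell\|R_\ell v\|_{B'}.
\]
Also $\sup|U''[g_1,g_2]|\lesssim\|g_1\|_B\|g_2\|_B$. By \eqref{e:hess}, Lemma~\ref{l:cluster} applies. It bounds each term in the resulting expansion of \eqref{e:ascum} by the product of these quantities, times a factor $e^{-c'\operatorname{dist}(B,B')/\ell}$ for each box $B'$ that occurs.

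It remains to sum over the boxes. For $g_2$ and for the terms $\|\nabla v_i\|_{B'}$, the Cauchy--Schwarz inequality gives $\ell^{d/2}[g_i]_z$ once $c$ is small. For the other terms, \eqref{e:R} reduces us to bounding
\[
\sum_{B'}e^{-c''\operatorname{dist}(B,B')/\ell}\,\ell^{-1}\|v_i\|_{B'}.
\]
Join $B'$ to $B$ by a shortest chain of adjacent boxes. Since $v_i$ has mean zero on $B$, the Poincar\'e inequality bounds $\ell^{-1}\|v_i\|_{B'}$ by a constant times the sum of $\|g_i\|_{B''}$ over the chain. The displayed sum is therefore also $O(\ell^{d/2}[g_i]_z)$. This proves \eqref{e:onebox}.
\end{proof}

\begin{remark}\label{r:smooth}
In arbitrary directions, $D^n\cV_\ell$ is a finite sum of cumulants of the one-site variables $D^kU(\eta(x))$ with $k\le n$. Lemma~\ref{l:cluster} then shows that for $n\ge2$ its kernel at $(x_1,\dots,x_n)$ is bounded by
\[
C(V,n,\ell)\exp\big(-c\operatorname{diam}\{x_1,\dots,x_n\}/\ell\big),
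\]
uniformly in $N$, $p$ and $F$. This constant does depend on higher derivatives of $V$.
\end{remark}

\begin{corollary}\label{c:W}
Uniformly in $F$, the following hold.
\begin{enumerate}
\item[(a)] $W_\ell(F)$ has operator norm $O(1)$.
\item[(b)] For every gradient $w$,
\[
\|W_\ell(F+w)g-W_\ell(F)g\|\lesssim\ell^{d/2}\|g\|_\infty\|w\|.
\]
\item[(c)] The field $r_g(x)=(Q_\ell W_\ell g)(x)-\sum_ig_i(x)(Q_\ell W_\ell e_i)(x)$ satisfies $\|r_g\|\lesssim\ell\|\nabla g\|$.
\end{enumerate}
\end{corollary}

\begin{proof}
Parts (a) and (b) are \eqref{e:hyper} with $n=2$ and $n=3$, since $\sum_z[f]_z^2\lesssim\|f\|^2$ and $[g]_z\lesssim\|g\|_\infty$. The $j$th component of $r_g(x)$ is $W_\ell[Q_\ell(\cdot-x)e_j,\,g-g(x)]$. Thus \eqref{e:hyper} gives
\[
|r_g(x)|^2\lesssim\ell^{-d}\sum_ye^{-c|y|/\ell}|g(x+y)-g(x)|^2 .
\]
Sum over $x$ and use $\|g(\cdot+y)-g\|\lesssim|y|\,\|\nabla g\|$.
\end{proof}

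\subsection{The vertex with two legs}

Let $\cH_\ell$ be the set of fields with $\|g\|_\infty\le1$ and $\|g\|+\ell\|\nabla g\|\le\ell^{d/2}$. On this set Corollary~\ref{c:W} gives $|W_\ell[f,g]|\lesssim\ell^d$. Along the process $F_\ell$ we can gain a power.

\begin{proposition}\label{p:two}
For every $q<\infty$ and all $f,g\in\cH_\ell$,
\[
\|W_\ell[f,g]\|_{L^q}\lesssim\ell^{d-1/10}.
\]
\end{proposition}

\begin{proof}
By translation invariance, $\E W_\ell u$ is a constant field for each $u\in\R^d$. We write it as $K_\ell u$, where $K_\ell$ is a symmetric matrix. Set
\[
m(\ell)^2=\sum_{i=1}^d\E\big|(Q_\ell W_\ell e_i)(0)-K_\ell e_i\big|^2 .
\]
By \eqref{e:hyper} we have $m(\ell)+|K_\ell|\lesssim1$.

\emph{Step 1: the mean.} Apply \eqref{e:twoscale} with $\ell'=L$ and $f=g=u$. Its left side vanishes by \eqref{e:const}, so $N^du\cdot K_\ell u=\Var(J_\ell,u)$. Since $C_L-C_\ell$ annihilates constants, Lemmas~\ref{l:poincare} and~\ref{l:C} give
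\[
\Var(J_\ell,u)\lesssim\E\|Q_\ell(W_\ell u-K_\ell u)\|^2\lesssim N^dm(\ell)^2|u|^2 .
\]
Therefore
\begin{equation}\label{e:K}
|K_\ell|\lesssim m(\ell)^2 .
\end{equation}

\emph{Step 2: comparison of two scales.} We claim that for $\ell\le\ell'$ and $f,g\in\cH_{\ell'}$,
\begin{equation}\label{e:quad}
\|W_{\ell'}[f,g]\|_{L^q}\lesssim(\ell')^d\big(m(\ell)^2+\ell/\ell'\big).
\end{equation}
We bound the two terms of \eqref{e:twoscale} in turn.

By Corollary~\ref{c:W}(b) and \eqref{e:conc}, $W_\ell[f,g]$ differs from its mean by $O(\ell^{d/2}(\ell')^{d/2})$ in $L^q$. This is acceptable since $d\ge2$. For the mean, use $\|f-Q_\ell f\|\lesssim\ell\|\nabla f\|$ and Corollary~\ref{c:W}(a),(c) to obtain
\[
\E W_\ell[f,g]=(f,K_\ell g)+O\big((\ell')^d\,\ell/\ell'\big).
\]
Together with \eqref{e:K}, this deals with the first term.

By Lemmas~\ref{l:poincare} and~\ref{l:C}, the covariance in \eqref{e:twoscale} is bounded by a constant times
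\[
\E\big[\|Q_\ell W_\ell f\|^2+\|Q_\ell W_\ell g\|^2\,\big|\,F_{\ell'}\big].
\]
Corollary~\ref{c:W}(c), stationarity and \eqref{e:K} give
\[
\E\|Q_\ell W_\ell g\|^2\lesssim m(\ell)^2\|g\|^2+\ell^2\|\nabla g\|^2 .
\]
By Corollary~\ref{c:W}(b) and \eqref{e:conc}, the variable $\|Q_\ell W_\ell g\|$ differs from its mean by $O(\ell^{d/2})$ in $L^{2q}$. The same holds for $f$. The covariance therefore has $L^q$ norm $O\big((\ell')^d(m(\ell)^2+(\ell/\ell')^2)\big)$, which proves \eqref{e:quad}.

Next we deduce a recursion for $m$. The $j$th component of $(Q_{\ell'}W_{\ell'}e_i)(0)$ is
\[
\sum_z(\ell')^{-d}\,W_{\ell'}\big[(\ell')^dQ_{\ell'}(\cdot)e_j,\ \chi^{\ell'}_ze_i\big].
\]
Both arguments lie in $C\cH_{\ell'}$. Each summand is $O(m(\ell)^2+\ell/\ell')$ in $L^2$ by \eqref{e:quad}, and is $O(e^{-c|z|/\ell'})$ by \eqref{e:hyper}. Take the geometric mean with weights $\frac34$ and $\frac14$ and sum over $z$. This yields
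\begin{equation}\label{e:rec}
m(\ell')\le C_0\big(m(\ell)^{3/2}+(\ell/\ell')^{3/4}\big),\qquad\ell\le\ell'\le L .
\end{equation}

\emph{Step 3: a scale at which $m$ is small.} For $n=1$, \eqref{e:duhamel} reads
\begin{equation}\label{e:riccati}
W_{\ell'}e_i=\E\Big[W_\ell e_i-\int_\ell^{\ell'}W_s\dot C_sW_se_i\,\frac{ds}s\ \Big|\ F_{\ell'}\Big].
\end{equation}
Put $\tau(\ell)=\operatorname{tr}K_\ell$ and $\gamma(s)=N^{-d}\sum_i\E(W_se_i,\dot C_sW_se_i)\ge0$. Pairing \eqref{e:riccati} with $e_i$ and taking expectations gives
\[
\tau(\ell)-\tau(\ell')=\int_\ell^{\ell'}\gamma(s)\frac{ds}s .
\]
So $\tau$ is bounded and nonincreasing.

Now apply $Q_{\ell'}$ to \eqref{e:riccati} and evaluate at the origin. The first term on the right has standard deviation $O((\ell/\ell')^{d/2})$, by Corollary~\ref{c:W}(b) and \eqref{e:conc}. The operators $W_s$ and $\dot C_s\ge0$ are bounded, so $N^{-d}\E\|W_s\dot C_sW_se_i\|^2\lesssim\gamma(s)$. By stationarity, the integrand thus contributes $O(\gamma(s)^{1/2})$ in $L^2$. The Cauchy--Schwarz inequality gives
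\[
m(\ell')\lesssim(\ell/\ell')^{d/2}+\big(\log(\ell'/\ell)\,(\tau(\ell)-\tau(\ell'))\big)^{1/2}.
\]

Fix $\delta\in(0,\frac12)$ with $2C_0\delta^{1/4}\le1$. Choose a large number $b$ and then a large integer $k$, both depending only on $d,\lambda,\Lambda$. If $L\ge b^k$, then $\tau$ decreases by $O(1/k)$ on one of the intervals $[b^{j-1},b^j]$, $1\le j\le k$. The last display then gives a scale $\ell_0\le b^k$ with $m(\ell_0)\le\delta$. If $L<b^k$, the proposition follows from Corollary~\ref{c:W}(a).

\emph{Step 4: iteration.} Put $\delta_j=\delta^{(5/4)^j}$ and $\ell_{j+1}=\ell_j\delta_j^{-2}$. By \eqref{e:rec} and induction on $j$,
\[
m(\ell)\le2C_0\delta_j^{3/2}\le\delta_{j+1}\qquad\text{for }\ell_{j+1}\le\ell\le L.
\]
Summing the geometric series in the exponent gives $\ell_{j+1}\le\ell_0\delta_j^{-10}$. Hence $m(\ell)\lesssim\ell^{-1/10}$. Finally, apply \eqref{e:quad} with $\ell=\sqrt{\ell'}$.
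\end{proof}

\subsection{Vertices of arbitrary order}

Let $\cS_\ell$ be the set of gradients $g$ with $\|g\|_\infty+\ell\|\nabla g\|_\infty\le1$. Let $\cA_\ell(x)$ be the set of all fields that satisfy the same bound and are supported in the ball of radius $\ell$ about $x$. For $n\ge1$ define
\[
T_n(\ell,x)=\ell^{-d}\sup\big\{|D^{n+1}\cV_\ell(F_\ell)[f,g_1,\dots,g_n]|:\ f\in\cA_\ell(x),\ g_i\in\cS_\ell\big\}.
\]
The law of $T_n(\ell,x)$ does not depend on $x$. Proposition~\ref{p:hyper} gives the deterministic bound
\begin{equation}\label{e:crude}
T_n(\ell,x)\lesssim\ell^{d(n-1)/2}.
\end{equation}
We first put the supremum inside the norm in Proposition~\ref{p:two}.

\begin{lemma}\label{l:T1}
Let $\beta=1/(40d+20)$. Then $\|T_1(\ell,x)\|_{L^q}\lesssim\ell^{-\beta}$ for every $q<\infty$.
\end{lemma}

\begin{proof}
Let $r=\ell^{1-\beta}$, $f\in\cA_\ell(x)$ and $g\in\cS_\ell$. We have
\[
\|g-Q_rg\|_\infty\lesssim r/\ell,\qquad|f-Q_rf|(y)\lesssim(r/\ell)\,e^{-c|y-x|/\ell}.
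\]
By \eqref{e:hyper}, replacing $f,g$ by $Q_rf,Q_rg$ changes $\ell^{-d}W_\ell[f,g]$ by $O(r/\ell)$. With $k_{y,i}=r^dQ_r(\cdot-y)e_i$ it follows that
\[
T_1(\ell,x)\lesssim\frac r\ell+\ell^{-d}r^{-2d}\sum_{|y-x|\le\ell}\ \sum_{y'\in\T}\ \sum_{i,j}\big|W_\ell[k_{y,i},k_{y',j}]\big| .
\]
Since $d\ge2$, the fields $k_{y,i}$ lie in $C\cH_\ell$. Each summand is therefore $O(\ell^{d-1/10})$ in $L^q$ by Proposition~\ref{p:two}. It is also $O(\ell^de^{-c|y-y'|/\ell})$ by \eqref{e:hyper}. Taking the geometric mean and summing gives
\[
\|T_1(\ell,x)\|_{L^q}\lesssim r/\ell+(\ell/r)^{2d}\ell^{-1/20}=2\ell^{-\beta}.\qedhere
\]
\end{proof}

The next theorem is the main result of this section.

\begin{theorem}\label{t:vertices}
For all $n\ge1$, $q<\infty$ and $\eps>0$ one has $\|T_n(\ell,x)\|_{L^q}\lesssim\ell^\eps$. In particular, for $f\in\cA_L(x)$ and $g_1,\dots,g_n\in\cS_L$,
\begin{equation}\label{e:final}
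|D^{n+1}\cV_L(0)[f,g_1,\dots,g_n]|\lesssim L^{d+\eps}.
\end{equation}
\end{theorem}

\begin{proof}
Write
\[
t_n(s)=\|T_n(s,0)\|_{L^q},\qquad T_j^*(s,x)=\max_{|z-x|\le s^2}T_j(s,z).
\]
A union bound gives $\|T_j^*(s,x)\|_{L^q}\lesssim s^{2d/q}t_j(s)$.

\emph{Step 1: joining two hyperedges.} Let $\emptyset\ne I\subset\{1,\dots,n\}$, and put $j=|I|$ and $i=n+1-j$. Let $f\in\cA_s(x)$ and $g_1,\dots,g_n\in\cS_s$. Set $Y=D^jJ_s[g_I]$ and $w=\dot C_sY$. We claim that
\begin{equation}\label{e:join}
s^{-d}\big|D^{i+1}\cV_s[f,g_{I^c},w]\big|\lesssim T_i(s,x)\,T_j^*(s,x)+s^{-1}.
\end{equation}

Write $w=\sum_zw_z$, where $w_z=\dot C_s(\chi_z^sY)$ is a gradient. By \eqref{e:Cdot}, each component of $w_z(y)$ or of $s\nabla w_z(y)$ has the form $s^{-d}(f',Y)$ with
\[
f'\in C(1+|y-z|/s)^{-M}\cA_s(z).
\]
Since $(f',Y)=D^{j+1}\cV_s[f',g_I]$, we get
\[
|w_z(y)|+s|\nabla w_z(y)|\lesssim(1+|y-z|/s)^{-M}\,T_j(s,z).
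\]
The sum of the $w_z$ with $|z-x|\le s^2$ therefore lies in $CT_j^*(s,x)\cS_s$. It contributes the first term in \eqref{e:join}.

For the remaining $z$ we use \eqref{e:crude} and Proposition~\ref{p:hyper}. Their contribution to the left side of \eqref{e:join} is at most a constant times
\[
s^{d(n-1)/2}\sum_{|z-x|>s^2}(1+|z-x|/s)^{-M}\lesssim s^{d(n-1)/2+d-M}.
\]
Taking $M$ large proves the claim.

\emph{Step 2: an integral inequality.} Use \eqref{e:duhamel} between the scales $1$ and $\ell$, with $g_1,\dots,g_n\in\cS_\ell$, and pair it with $f\in\cA_\ell(0)$. The term at scale $1$ is $O(\ell^d)$ by Proposition~\ref{p:hyper}.

At a scale $s\le\ell$ we have $\cS_\ell\subset\cS_s$. Moreover $f=\sum_x\chi_x^sf$ is a sum of $O((\ell/s)^d)$ fields, each in some $C\cA_s(x)$. We apply \eqref{e:join} to each of them. The resulting bound does not depend on $f$ or on the $g_i$, so we may take the supremum over these. Conditional expectations contract $L^q$, and the process is stationary. Hence
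\begin{equation}\label{e:hier}
t_n(\ell)\lesssim1+\int_1^\ell\sum_{\substack{i+j=n+1\\ i,j\ge1}}\big\|T_i(s,0)\,T_j^*(s,0)\big\|_{L^q}\,\frac{ds}s .
\end{equation}

\emph{Step 3: induction on $n$.} The case $n=1$ is Lemma~\ref{l:T1}. Let $n\ge2$, and assume the theorem for all smaller orders, with every $q$ and $\eps$. We may suppose that $q\ge8d/\beta$.

If $i,j<n$, the corresponding term of the integrand in \eqref{e:hier} is $O(s^\eps)$. This follows from H\"older's inequality and the induction hypothesis, used with a large integrability exponent.

Two terms remain, namely $(i,j)=(1,n)$ and $(n,1)$. By Lemma~\ref{l:T1} and Markov's inequality, the event $T_1^*(s,0)>s^{-\beta/2}$ has probability $O(s^{-M})$ for every $M$. On this event we use \eqref{e:crude}. The two terms are then bounded by a constant times
\[
s^{-\beta/2+2d/q}\,t_n(s)+s^{-1}\le s^{-\beta/4}t_n(s)+s^{-1}.
\]
We arrive at
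\[
t_n(\ell)\le C\ell^\eps+C\int_1^\ell s^{-\beta/4}t_n(s)\frac{ds}s .
\]
The function $t_n$ is bounded on $[1,L]$ by \eqref{e:crude}, and $s^{-1-\beta/4}$ is integrable on $[1,\infty)$. Gr\"onwall's inequality gives $t_n(\ell)\lesssim\ell^\eps$.

Finally, $F_L=0$ is deterministic, so the case $\ell=L$ is \eqref{e:final}.
\end{proof}

\section{Application: smoothness of the surface tension}\label{s:appl}

Let $V$ satisfy only \eqref{e:convex}. Let $V_\delta$ be its convolution with an even, nonnegative mollifier supported in the ball of radius $\delta$. Then $V_\delta$ satisfies \eqref{e:convex} with the same constants, and its derivatives of order at least two are bounded. Moreover
\begin{equation}\label{e:moll}
\sup|V_\delta-V|\le\tfrac12\Lambda\delta^2 .
\end{equation}

\subsection{Cumulants of macroscopic averages}

\begin{proof}[Proof of Theorem~\ref{t:clt}]
For fixed $N$, \eqref{e:moll} implies that all moments under the mollified measure converge as $\delta\to0$. Our constants do not depend on $\delta$, so we may assume that $V$ is smooth.

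Take $L=N$. Since $R_N=N^{-2}\Pi$, the function $(1-\Pi)\zeta$ has law $\mu_{N,p}$ under $\langle\cdot\rangle_{N,0}$. Put
\[
v_i=N^{-1}G_N(1-\Pi)h_i(\cdot/N).
\]
Then $X_{v_i}=N^{d/2}\Phi_N(h_i)$. For $n\ge3$ the second identity in \eqref{e:shift} gives
\[
\kappa(X_{v_1},\dots,X_{v_n})=-D^n\cV_N(0)[\nabla v_1,\dots,\nabla v_n].
\]
The discrete Fourier coefficients of $h_i(\cdot/N)$ are summable uniformly in $N$, and nonzero frequencies satisfy $|\xi|\gtrsim1/N$. Hence $\nabla v_i\in C\cS_N$, with $C$ depending on $h_i$. Split $\nabla v_1$ into the $O(1)$ fields $\chi_z^N\nabla v_1$ and apply \eqref{e:final}. The cumulant above is $O(N^{d+\eps})$. Dividing by $N^{dn/2}$ proves the theorem.
\end{proof}

\subsection{Changing the tilt}

A nonzero constant field is not a gradient on $\T$, so \eqref{e:final} does not apply to it directly. It is a gradient locally, and this suffices when $N\gg L$.

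\begin{lemma}\label{l:tilt}
Let $V$ be as in Section~\ref{s:flow}. For $n\ge3$, $\eps>0$ and $L\ge1$,
\[
\limsup_{N\to\infty}\ \sup_{p\in\R^d}|D^n\sigma_{L,N}(p)|\lesssim L^\eps .
\]
\end{lemma}

\begin{proof}
Let $u_1,\dots,u_n$ be unit vectors, and let $\chi(x)=(1-|x|/L)_+$. Then $\chi u_1\in C\cA_L(0)$ and $\sum_x\chi(x)\gtrsim L^d$. By \eqref{e:const} and translation invariance,
\[
D^n\cV_L(0)[\chi u_1,u_2,\dots,u_n]=\Big(\sum_x\chi(x)\Big)D^n\sigma_{L,N}(p)[u_1,\dots,u_n].
\]
Choose $\psi\in C_c^\infty((-\frac12,\frac12)^d)$ equal to $1$ on the ball of radius $\frac14$, and set
\[
g_i=\nabla\big(\psi(x/N)\,u_i\cdot x\big).
\]
For large $N$, the field $g_i$ lies in $C\cS_L$ and equals $u_i$ on the ball of radius $N/8$. By Remark~\ref{r:smooth}, replacing $u_2,\dots,u_n$ by $g_2,\dots,g_n$ changes the left side by at most $C(V,n,L)N^{dn}e^{-cN/L}$. This tends to zero uniformly in $p$. The lemma now follows from \eqref{e:final}.
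\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{t:main}]
For $j\ge0$ let $\sigma^{(j)}_N$ be the function $\sigma_{2^j,N}$ built from the potential $V_\delta$ with $\delta=2^{-jd/2}$. We keep the notation $\sigma_N$ for the original potential. By Lemma~\ref{l:sigma} and \eqref{e:moll},
\[
\sup_p|\sigma_N^{(j)}(p)-\sigma_N(p)|\lesssim2^{-jd}.
\]
Along the sequence that defines $\sigma$, the convex functions $\sigma_N^{(j)}-\sigma_N(0)$ are therefore locally bounded. Let $\sigma^{(j)}$ be a locally uniform subsequential limit. By Lemmas~\ref{l:sigma} and~\ref{l:tilt} it is smooth, and
\[
\|\sigma^{(j)}-\sigma\|_\infty\lesssim2^{-jd},\qquad\|D^n\sigma^{(j)}\|_\infty\lesssim2^{j\eps}\quad(n\ge2).
\]
The constants depend only on $n,\eps,d,\lambda,\Lambda$.

Take $\eps=1$ and put $\rho_j=\sigma^{(j+1)}-\sigma^{(j)}$. For every $n\ge1$, the Landau--Kolmogorov inequality on $\R^d$ gives
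\[
\|D^n\rho_j\|_\infty\lesssim\|\rho_j\|_\infty^{1/2}\,\|D^{2n}\rho_j\|_\infty^{1/2}\lesssim2^{-j(d-1)/2}.
\]
Thus the series $\sigma-\sigma^{(0)}=\sum_{j\ge0}\rho_j$ converges uniformly, together with all its derivatives. The derivatives of $\sigma^{(0)}$ of order $n\ge2$ are bounded by constants depending only on $n,d,\lambda,\Lambda$. The same is therefore true of $\sigma$.
\end{proof}

\appendix
\section{Cumulants and clustering}\label{s:app}

The joint cumulant of random variables $A_1,\dots,A_k$ is
\[
\kappa(A_1,\dots,A_k)=\sum_\pi(-1)^{|\pi|-1}(|\pi|-1)!\prod_{I\in\pi}\Big\langle\prod_{i\in I}A_i\Big\rangle,
\]
where $\pi$ runs over the partitions of $\{1,\dots,k\}$. It is multilinear, and for $k\ge2$ it is unchanged when constants are added to the variables. It vanishes if the variables split into two nonempty groups across which all mixed moments factorise. If the measure is tilted by $e^{tX}$, its derivative at $t=0$ is $\kappa(A_1,\dots,A_k,X)$.

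We end with the clustering estimate used in Section~\ref{s:bounds}. Its proof combines the Helffer--Sj\"ostrand formula with the Combes--Thomas argument \cite{CT}. We write $\partial$ for the gradient with respect to $\zeta\in\R^\T$.

\begin{lemma}\label{l:cluster}
Let $\langle\cdot\rangle$ be expectation under a smooth density $e^{-S}$ on $\R^\T$. Assume that $S''=\nabla^*b\nabla+R_\ell$, where the symmetric matrices $b(\zeta,x)$ satisfy $\lambda\le b\le\Lambda$. For smooth $A$ put
\[
|A|_\ell=\sup_\zeta\,(\partial A,H_\ell^{-1}\partial A)^{1/2}.
\]
Let $k\ge2$, and suppose that $A_i$ depends only on the values of $\zeta$ within distance $C\ell$ of a point $z_i$. Let $a_i=|A_i|_\ell$ for $i\ge2$, and let $a_1$ be either $|A_1|_\ell$ or $\sup|A_1|$. Then
\[
|\kappa(A_1,\dots,A_k)|\lesssim a_1\cdots a_k\,\exp\big(-c\operatorname{diam}\{z_1,\dots,z_k\}/\ell\big).
\]
\end{lemma}

\begin{proof}
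We may assume that the $A_i$ are centred. Since $S''\gtrsim H_\ell$, the Poincar\'e inequality gives $\langle|A_i|^q\rangle^{1/q}\lesssim a_i$ for every $q<\infty$. By H\"older's inequality this settles the case in which the diameter is $O(\ell)$.

Otherwise the variables split into two nonempty groups that depend on sets $\Omega_1,\Omega_2\subset\T$ at a distance $r$ comparable to the diameter. Let the first group contain $A_1$. Let $A$ be a product of variables from the first group, and $Y$ a product of variables from the second. We claim that
\begin{equation}\label{e:cov}
|\Cov(A,Y)|\lesssim e^{-cr/\ell}\,\langle A^2\rangle^{1/2}\,\big\langle(\partial Y,H_\ell^{-1}\partial Y)\big\rangle^{1/2}.
\end{equation}
Given this, the Leibniz rule and H\"older's inequality show that every mixed moment factorises, up to an error $O(e^{-cr/\ell})$ times the product of the relevant $a_i$. The cumulant formed from the factorised moments vanishes, and the lemma follows.

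To prove \eqref{e:cov}, consider the form
\[
\cE(u,u')=\sum_{x,y}\langle\partial_yu_x\,\partial_yu'_x\rangle+\langle(u,S''u')\rangle
\]
on maps $u,u':\R^\T\to\R^\T$. The Helffer--Sj\"ostrand formula states that $\Cov(A,Y)=\langle(\partial A,u)\rangle$, where $u$ is the solution of
\[
\cE(u,u')=\langle(\partial Y,u')\rangle\qquad\text{for all }u'.
\]
Let $\omega(x)=c\,\ell^{-1}\min\{r,\operatorname{dist}(x,\Omega_2)\}$ and $\tilde u=e^\omega u$.

Conjugation by $e^\omega$ leaves the first part of $\cE$ unchanged. By the discrete product rule and the kernel bound in \eqref{e:R}, it changes $(\tilde u,S''\tilde u)$ by $O(c)\,(\tilde u,H_\ell\tilde u)$. For small $c$ we thus have $\cE(e^{-\omega}\tilde u,e^\omega\tilde u)\ge\frac12\cE(\tilde u,\tilde u)$. Test the equation for $u$ with $u'=e^\omega\tilde u$. Since $\omega=0$ on $\Omega_2$, we obtain
\[
\cE(\tilde u,\tilde u)\lesssim\big\langle(\partial Y,H_\ell^{-1}\partial Y)\big\rangle .
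\]

On $\Omega_1$ we have $\omega=cr/\ell$. Integration by parts therefore gives
\[
\Cov(A,Y)=e^{-cr/\ell}\langle(\partial A,\tilde u)\rangle=e^{-cr/\ell}\langle A\,\Xi\rangle,\qquad\Xi=\sum_x(\tilde u_x\partial_xS-\partial_x\tilde u_x).
\]
A second integration by parts yields
\[
\langle\Xi^2\rangle=\sum_{x,y}\langle\partial_x\tilde u_y\,\partial_y\tilde u_x\rangle+\langle(\tilde u,S''\tilde u)\rangle\le\cE(\tilde u,\tilde u).
\]
The Cauchy--Schwarz inequality now gives \eqref{e:cov}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABKM} S.~Adams, S.~Buchholz, R.~Koteck\'y and S.~M\"uller. Cauchy--Born rule from microscopic models with non-convex potentials. arXiv:1910.13564.

\bibitem{AD} S.~Armstrong and P.~Dario. Quantitative hydrodynamic limits of the Langevin dynamics for gradient interface models. \emph{Electron. J. Probab.} 29 (2024).

\bibitem{AFK} S.~Armstrong, S.~Ferguson and T.~Kuusi. Higher-order linearization and regularity in nonlinear homogenization. \emph{Arch. Ration. Mech. Anal.} 237 (2020).

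\bibitem{AS} S.~Armstrong and C.~Smart. Quantitative stochastic homogenization of convex integral functionals. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49 (2016).

\bibitem{AW} S.~Armstrong and W.~Wu. $C^2$ regularity of the surface tension for the $\nabla\phi$ interface model. \emph{Comm. Pure Appl. Math.} 75 (2022).

\bibitem{BBD} R.~Bauerschmidt, T.~Bodineau and B.~Dagallier. Stochastic dynamics and the Polchinski equation: an introduction. \emph{Probab. Surv.} 21 (2024).

\bibitem{BL} H.~J.~Brascamp and E.~H.~Lieb. On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation. \emph{J. Funct. Anal.} 22 (1976).

\bibitem{BY} D.~Brydges and H.-T.~Yau. Grad $\phi$ perturbations of massless Gaussian fields. \emph{Comm. Math. Phys.} 129 (1990).

\bibitem{CS} A.~Chandra and H.~Shen. Moment bounds for SPDEs with non-Gaussian fields and application to the Wong--Zakai problem. \emph{Electron. J. Probab.} 22 (2017).

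\bibitem{CT} J.-M.~Combes and L.~Thomas. Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators. \emph{Comm. Math. Phys.} 34 (1973).

\bibitem{CoS} J.~Conlon and T.~Spencer. A strong central limit theorem for a class of random surfaces. \emph{Comm. Math. Phys.} 325 (2014).

\bibitem{DGI} J.-D.~Deuschel, G.~Giacomin and D.~Ioffe. Large deviations and concentration properties for $\nabla\varphi$ interface models. \emph{Probab. Theory Related Fields} 117 (2000).

\bibitem{Duch} P.~Duch. Flow equation approach to singular stochastic PDEs. arXiv:2109.11380.

\bibitem{FS} T.~Funaki and H.~Spohn. Motion by mean curvature from the Ginzburg--Landau $\nabla\phi$ interface model. \emph{Comm. Math. Phys.} 185 (1997).

\bibitem{GK} K.~Gaw\k{e}dzki and A.~Kupiainen. Block spin renormalization group for dipole gas and $(\nabla\phi)^4$. \emph{Ann. Physics} 147 (1983).

\bibitem{GOS} G.~Giacomin, S.~Olla and H.~Spohn. Equilibrium fluctuations for $\nabla\varphi$ interface model. \emph{Ann. Probab.} 29 (2001).

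\bibitem{HS} B.~Helffer and J.~Sj\"ostrand. On the correlation for Kac-like models in the convex case. \emph{J. Statist. Phys.} 74 (1994).

\bibitem{NS} A.~Naddaf and T.~Spencer. On homogenization and scaling limit of some gradient perturbations of a massless free field. \emph{Comm. Math. Phys.} 183 (1997).

\bibitem{Pol} J.~Polchinski. Renormalization and effective Lagrangians. \emph{Nuclear Phys. B} 231 (1984).

\end{thebibliography}

\end{document}
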